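\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Be}{\mathbf e}

\begin{document}

\title{The topological types of embedded constant mean curvature surfaces in Euclidean three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all surfaces, of finite or infinite topological type, which can be properly embedded in $\R^3$ with nonzero constant mean curvature. Apart from orientability, the only obstructions are those found by Alexandrov, by Meeks, and by Korevaar, Kusner and Solomon. In particular there are embedded examples with three ends and any genus. The proof rests on a gluing theorem for balanced graphs with long edges. It dispenses with the flexibility, integrality and separation hypotheses in the embedded construction of Breiner and Kapouleas, and it allows neck sizes with arbitrary ratios.
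\end{abstract}

\maketitle

\section{Introduction}

A surface in $\R^3$ whose area is stationary under volume preserving variations has constant mean curvature. When the constant is not zero we scale it to $1$ and speak of a CMC surface. The round sphere and the unduloids of Delaunay \cite{Del} are properly embedded examples. We ask which other surfaces can be embedded in this way.

Three obstructions are known. A closed embedded CMC surface is a sphere, by Alexandrov \cite{Al}. A properly embedded one of finite topology cannot have exactly one end, by Meeks \cite{Me}. If it has two ends it is an unduloid, by Korevaar, Kusner and Solomon \cite{KKS}.

The existence theory starts with Kapouleas \cite{Ka1}, who converted balanced weighted graphs into CMC surfaces. In general his surfaces have self-intersections. Breiner and Kapouleas \cite{BK} sharpened the construction and obtained embedded surfaces from every \emph{flexible, pre-embedded} graph. In such a graph the edges have even integer lengths which can be varied independently, adjacent edges meet at angles of at least $\pi/3$, nonadjacent edges are more than $2$ apart, and no two rays have the same direction. Their examples with three ends have genus $0$ or $1$. Traizet \cite{Tr} treated planar graphs by another method, under similar hypotheses. The strongest result we know is that of Kleene \cite{Kl}, who realizes every genus with any number $k\ge4$ of ends. Among finite types this leaves three ends and genus at least two. Particular examples of infinite topology, such as the doubly periodic surfaces of Lawson \cite{La}, have long been known, but we know of no general result for infinite types.

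We prove in Theorem \ref{classification} that there are no further obstructions:
\begin{quote}\itshape
A connected surface without boundary can be properly embedded in $\R^3$ as a CMC surface if and only if it is orientable and is not a closed surface of positive genus, a once punctured closed surface, or a twice punctured closed surface of positive genus.
\end{quote}
This follows from a gluing result, Theorem \ref{main}. It says that every embedded balanced graph with small positive weights and suitable angles is approximated, after a large dilation, by an embedded CMC surface whose ends carry exactly the prescribed forces. Of the conditions in \cite{BK} listed above only the angle condition remains, in a weaker form. The smallness required of the weights does not depend on the graph or on their ratios. The price is the dilation: we do not treat short edges, nor the negative weights which give immersed surfaces in \cite{BK}.

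The subsections below describe the argument.

\subsection*{The graphs and the angle condition}
A neck of weight $\tau$ holds the two spheres it joins about $2\tau\log(1/\tau)$ apart. As observed in \cite{BK}, this makes the angle $\pi/3$ permissible. We use the same gap to go slightly below $\pi/3$. That leaves room to put any number of very light rungs across an equilateral triangle, which gives three ends and any genus. For infinite topology we use a sequence of graphs, on ever larger scales and with ever lighter new edges.

\subsection*{The equation and the parameters}
We need estimates which are uniform in the ratios of the weights, and so we do not perturb an approximate solution in the normal direction. We join spheres by opening nodes, as Traizet does \cite{Tr}, and solve $\Delta X+2X_x\times X_y=0$ on the resulting Riemann surface. The positions and sizes of the nodes are chosen to make $X$ conformal. Only one linear operator has to be inverted, and it lives on the round sphere. As in \cite{Ka1,BK}, we first solve modulo a substitute for its cokernel and then remove that term by conservation laws.

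\subsection*{Closing the cycles}
This produces a surface with translational periods around the cycles of the graph. Long Delaunay pieces, whose length varies with their weight, were used to close cycles in \cite{Ka2} and in the end-to-end constructions of \cite{Ra,JP}. We use the fact that the period of an unduloid increases with its weight. A long piece therefore behaves like a spring under tension, and the period problem is monotone, much as in Connelly's energy method for frameworks \cite{Co}. This is what replaces flexibility.

\subsection*{Outline of the Paper}
Section \ref{graphs} constructs the graphs. Section \ref{blocks} collects the conservation laws and the facts we quote. Section \ref{initial} defines the initial surfaces, and Section \ref{linear} treats the equation. Section \ref{geometry} proves the estimates needed for embeddedness and for the periods. The main theorems are proved in Section \ref{final}.

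\subsection*{Notation and Conventions}
The unit sphere has $H\equiv1$. We write $\lambda(\tau)=\tau\log(1/\tau)$. The number $\sigma\in(0,\sigma_0]$ is an upper bound for all weights, and the absolute constant $\sigma_0$ is decreased finitely many times without comment. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. The symbol $o(1)$ denotes a quantity bounded by a function of $\sigma$ alone which tends to $0$ with $\sigma$. One more absolute constant, $C_0$, is fixed in Lemma \ref{twochains}. The constants $C$ do not depend on it, and $\sigma_0$ is chosen after it. The dot product on $\mathbb C^3$ is complex bilinear.

\section{Graphs}\label{graphs}

\begin{definition}
Consider finitely many vertices in $\R^3$, segments joining them (edges), and half-lines starting at them (rays), with at least one ray. Give each edge or ray $e$ a weight $\tau(e)>0$. Its \emph{force} at an endpoint $p$ is $\tau(e)v_{e,p}$, where $v_{e,p}$ is the unit vector pointing from $p$ along $e$. We call this a \emph{network} $\Gamma$ if it is connected, distinct edges or rays meet at most in a common endpoint, and the forces at each vertex sum to zero. Its \emph{genus} is its first Betti number.

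The network is \emph{$\sigma$-admissible} if all weights are at most $\sigma$ and, for distinct $e,e'$ with a common endpoint $p$,
\begin{equation}\label{angle}
\angle(v_{e,p},v_{e',p})\ \ge\ \frac\pi3-\frac{\lambda(\tau(e))+\lambda(\tau(e'))}{\sqrt3}+C_0\sigma .
\end{equation}
\end{definition}

If all angles of a network are at least $\pi/3$, then multiplying the weights by a small factor makes it $\sigma$-admissible, with $\sigma$ the largest weight. This applies to all connected pre-embedded graphs of \cite{BK}, flexible or not. Note also that \eqref{angle} forces all angles to be at least $1$.

The \emph{thickening} of a locally finite graph is the orientable surface obtained by replacing vertices with holed spheres, and edges and rays with annuli. It has the same genus and the same ends as the graph. An end is planar exactly when it has a neighborhood in the graph without cycles.

\subsection*{Networks with three rays}

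\begin{lemma}\label{three}
For every $g\ge0$ there is a $\sigma$-admissible network of genus $g$ with three rays, whose directions are pairwise linearly independent, and with all weights less than $\sigma$.
\end{lemma}

\begin{proof}
Put $\kappa=\sigma/3$. For $g=0$ take three coplanar rays of weight $\kappa$ at angles $2\pi/3$. For $g\ge1$ we work in a plane. For small $\varepsilon>0$ let
\[
h_i=\kappa/\sqrt3+(i-1)\varepsilon,\qquad A_0=0,\qquad A_i=A_{i-1}+(h_i/\kappa,-1)\quad(1\le i\le g),
\]
and let $A_i'$ be the mirror image of $A_i$ in the vertical axis. Give the slanted edges $A_{i-1}A_i$ and $A'_{i-1}A'_i$ the weight $|(h_i,-\kappa)|$. Give the horizontal edge $A_iA_i'$ the weight $\varepsilon$ if $1\le i<g$, and the weight $\kappa$ if $i=g$. Attach rays with forces $(0,2\kappa)$, $(h_g+\kappa,-\kappa)$, $(-h_g-\kappa,-\kappa)$ at $A_0$, $A_g$, $A_g'$.

This is a network of genus $g$, and for small $\varepsilon$ its weights are less than $\sigma$. As $\varepsilon\to0$, each angle tends either to $\pi/3$ or to a limit larger than $\pi/2$. In the first case one of the two edges is slanted, so its weight is at least $\kappa$. Since $\lambda(\sigma/3)/\sqrt3>C_0\sigma$, condition \eqref{angle} holds for small $\varepsilon$.
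\end{proof}

\subsection*{Towers}
In the next definition one should think of $\Gamma_{j+1}$ as drawn on a scale so large that all earlier networks have shrunk to the origin.

\begin{definition}
A \emph{$\sigma$-admissible tower} is a sequence of networks $\Gamma_1,\Gamma_2,\dots$, each with a vertex at the origin and with weights at most $\sigma$, such that:
\begin{enumerate}
\item \eqref{angle} holds at every vertex of $\Gamma_j$, except possibly at the origin when $j\ge2$;
\item the rays of $\Gamma_j$ have pairwise distinct directions;
\item no ray of $\Gamma_{j+1}$ starts at the origin, and the forces at the origin of $\Gamma_{j+1}$ are exactly the forces of the rays of $\Gamma_j$.
\end{enumerate}
Its \emph{graph} $\Gamma_\infty$ is formed from the disjoint union of the $\Gamma_j$ as follows. Delete all rays, and delete the origin of $\Gamma_j$ for $j\ge2$. Attach each edge which started at the origin of $\Gamma_{j+1}$ to the endpoint of the ray of $\Gamma_j$ with the same force. The edges coming from $\Gamma_j$ are said to have \emph{level} $j$.
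\end{definition}

The space $\mathcal E$ of ends of an open surface is compact, metrizable and totally disconnected. The nonplanar ends form a closed subset $\mathcal E'$, which is empty exactly when the genus is finite. By the theorem of Ker\'ekj\'art\'o and Richards \cite{Ri}, a connected open orientable surface is determined by its genus and the homeomorphism type of the pair $(\mathcal E,\mathcal E')$.

\begin{prop}\label{towers}
Let $S$ be a connected open orientable surface which has infinite genus or at least three ends. Then $S$ is the thickening of the graph of a $\sigma$-admissible tower.
\end{prop}

\begin{proof}
\emph{Three moves.} Suppose $\Gamma_j$ has been constructed, with ray forces $F_1,\dots,F_k$ of length less than $\sigma$ and pairwise independent directions $v_1,\dots,v_k$. By balancing, $\sum F_i=0$. The \emph{trivial move} takes for $\Gamma_{j+1}$ the edges $[0,v_i]$ of weight $|F_i|$, with a ray of force $F_i$ at each $v_i$. The other two moves modify this network, using a small $\kappa>0$.

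To \emph{sprout} from the first ray, choose a unit vector $n$ with $|n\cdot v_1|<1/4$ which lies in no plane spanned by two of the $v_i$. Change $F_1$ to $F_1-\kappa n$ on the ray at $v_1$, and add a ray of force $\kappa n$ at $v_1$. (This is the graph version of adding an end, as in \cite{MPP}.)

We may \emph{bridge} the first two rays if $\angle(v_1,v_2)\le3/4$ and any three of the $v_i$ are independent. Add the edge $[v_1,v_2]$ with weight $\kappa$. With $n=(v_2-v_1)/|v_2-v_1|$, change the forces of the rays at $v_1$, $v_2$ to $F_1-\kappa n$, $F_2+\kappa n$. These two rays bend away from each other.

Each modification takes place in a plane which meets the other edges and rays only at the origin, so the result is a network. For small $\kappa$ the weights stay below $\sigma$, and all angles away from the origin exceed $1.1>\pi/3+C_0\sigma$. The directions of the old rays move as little as we like. Pairwise independence of the directions is preserved, and so is independence of all triples if it held before.

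\emph{The labels.} Choose finite partitions $\mathcal U_0,\mathcal U_1,\dots$ of $\mathcal E$ into nonempty open and closed sets, each refining the previous one, with diameters tending to $0$. If $S$ has finite genus $g$, let $\mathcal U_0$ have three members. Take $\Gamma_1$ from Lemma \ref{three}, and label its rays by these members. If the genus is infinite, let $\mathcal U_0=\{\mathcal E\}$. Let $\Gamma_1$ consist of four rays of weight $\sigma/2$ pointing to the vertices of a regular tetrahedron, all labelled $\mathcal E$.

We proceed in rounds. After round $i$ the labels in use are exactly the members of $\mathcal U_i$, and a member disjoint from $\mathcal E'$ labels only one ray. A ray continued by a move keeps its label. Round $i+1$ consists of a trivial move and the following two steps.

First, for each $U\in\mathcal U_i$ which meets $\mathcal E'$, sprout new rays labelled $U$ from rays labelled $U$ until their directions are $\frac14$-dense in $\mathbb S^2$. This is possible because two successive sprouts reach any neighborhood of any direction. Then bridge twice each pair of rays labelled $U$ whose angle is at most $0.6$, with weights so small that these angles stay below $3/4$. Since $\mathbb S^2$ is connected, the bridges link all the rays labelled $U$. They also create a cycle.

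Second, write each $U\in\mathcal U_i$ as a union of members $U_1,\dots,U_s$ of $\mathcal U_{i+1}$, where $U_1$ meets $\mathcal E'$ if $U$ does. Change the label $U$ to $U_1$, and sprout from rays with this label one new ray for each of $U_2,\dots,U_s$.

\emph{The topology.} For $U\in\mathcal U_i$ let $\Gamma[U]$ be the part of $\Gamma_\infty$ which grows from the rays labelled $U$ after round $i$. These parts are infinite, and they are the components of the complement of the finite graph built up to that time. They are nested in the same way as the sets $U$. The part $\Gamma[U]$ contains a cycle if and only if $U$ meets $\mathcal E'$. Hence the thickening has end space $\mathcal E$ and nonplanar ends $\mathcal E'$. If $\mathcal E'$ is empty, no bridge is used and the genus is $g$.
\end{proof}

\section{The Building Blocks}\label{blocks}

\subsection*{The equation and its conservation laws}
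For a map $X$ from an oriented Riemannian surface to $\R^3$, let $J(X)$ be the cross product of the derivatives of $X$ along a positive orthonormal frame. The equation
\begin{equation}\label{H}
\Delta X+2J(X)=0
\end{equation}
is conformally invariant, and its $W^{2,8}_{\rm loc}$ solutions are smooth. A conformal immersion which solves it has $H\equiv1$. The inclusion $\iota:\mathbb S^2\to\R^3$ is a solution. In a conformal coordinate $z=x+iy$, with $*dx=dy$, put
\[
\omega_X=*dX+X\times dX,\qquad \mu_X=X\times{*dX}-|X|^2dX,\qquad Q=(X_z\cdot X_z)\,dz^2 .
\]
For any $X$ and any holomorphic vector field $h\partial_z$, differentiation gives
\begin{equation}\label{laws}
d\omega_X=(\Delta X+2J(X))\,dA,\qquad d\big(h\,X_z\cdot X_z\,dz\big)=i\,(\Delta X+2J(X))\cdot hX_z\,dA .
\end{equation}
For a solution, $Q$ is therefore holomorphic and $\omega_X$ is closed. The form $\mu_X$ is then closed too, because
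$X\times(X_x\times X_y)=(X\cdot X_y)X_x-(X\cdot X_x)X_y$. The periods of $\omega_X$ and $\mu_X$ are the force and torque of \cite{KKS}. For $a\in\R^3$ we have $a\times(X\times dX)=d((a\cdot X)X)-2(a\cdot X)dX$. So on every loop
\begin{equation}\label{torque}
\oint\omega_{X-a}=\oint\omega_X,\qquad \oint\mu_{X-a}=\oint\mu_X-a\times\oint\omega_X .
\end{equation}

\subsection*{Delaunay surfaces}
The unduloid of parameter $\tau\in(0,1/4]$ is generated by a focus of a rolling ellipse with semi-axes $1/2$ and $\sqrt\tau$. The period of $\omega$ around a neck is parallel to the axis and has length $2\pi\tau$. The translational period is the perimeter of the ellipse,
\[
T(\tau)=\int_0^{2\pi}\big(\tfrac14\sin^2s+\tau\cos^2s\big)^{1/2}ds ,
\]
which is strictly increasing. As $\tau\to0$ we have $T\to2$, and the unduloid tends to a string of unit spheres. For $0<|F|\le1/4$ put $P(F)=T(|F|)F/|F|$. If $F\ne F'$ have lengths $s,s'$ and make an angle $\vartheta$, then
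\begin{equation}\label{monotone}
(P(F)-P(F'))\cdot(F-F')=(T(s)-T(s'))(s-s')+(T(s)s'+T(s')s)(1-\cos\vartheta)>0 .
\end{equation}

\begin{theorem}[\cite{Al,Me,KKS}]\label{known}
Let $\Sigma\subset\R^3$ be a connected, properly embedded CMC surface of finite topology. If $\Sigma$ is compact, it is a round sphere. Otherwise it has at least two ends, and each end converges exponentially to an unduloid. If it has exactly two ends, it is an unduloid.
\end{theorem}

\section{Construction of the Initial Surfaces}\label{initial}

We now use an abstract graph $G$ with one vertex for each sphere and one edge for each neck. It is connected and locally finite, possibly infinite, and has no loops or multiple edges.

\begin{definition}
A \emph{flow} on $G$ assigns vectors $F_{pq}=-F_{qp}\in\R^3$ to adjacent vertices, with $\sum_qF_{pq}=0$ for each $p$. A \emph{configuration} is $G$ together with a flow $F^0_{pq}=\tau_{pq}v_{pq}$, where $|v_{pq}|=1$, $0<\tau_{pq}\le\sigma$, and $\angle(v_{pq},v_{pq'})\ge1$ for $q\ne q'$. A flow $F$ is \emph{close} if $|F_{pq}-F^0_{pq}|\le\sigma\tau_{pq}$ on every edge.
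\end{definition}

The valences are bounded by an absolute constant. We drop the indices $pq$ when one edge is under discussion.

\subsection*{The parameters}
Take a copy $S_p$ of $\mathbb S^2$ for each vertex. For each edge choose a positive orthonormal frame $(\Be_1,\Be_2,v)$ for $pq$, and use $(\Be_1,-\Be_2,-v)$ for $qp$. The frame defines a stereographic coordinate $z^0=z^0_{pq}$ on $S_p$ by
\[
\iota=\frac{(\operatorname{Re}z^0)\Be_1+(\operatorname{Im}z^0)\Be_2+(1-|z^0|^2/4)v}{1+|z^0|^2/4}.
\]
The discs $\{|z^0_{pq}|<2/5\}$ in $S_p$ are disjoint.

Put $\epsilon=\sigma^{1/5}$ and $\delta=\sigma^{1/6}$. Let $\mathcal P$ be the set of families $\xi$ consisting of maps $u_p:S_p\to\R^3$, complex numbers $\zeta_{pq}$ and $t_{pq}=t_{qp}$, and vectors $c_{pq}=-c_{qp}\in\R^3$, such that
\begin{equation}\label{box}
\|u_p\|_{W^{2,8}}\le\epsilon,\qquad|\zeta|\le\delta,\qquad|t-\tau^2/4|\le\delta\tau^2,\qquad|c+F^0|\le\epsilon\tau .
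\end{equation}
Recall that $W^{2,8}\subset C^{1,3/4}$. We give each $u_p$ the $C^1$ topology and $\mathcal P$ the product topology. Then $\mathcal P$ is compact and convex.

\subsection*{The surface $M$ and the map $X$}
Let $z_{pq}=z^0_{pq}-\zeta_{pq}$. For a given edge write $z=z_{pq}$, $w=z_{qp}$ and $\rho=|t|^{1/2}=(\frac12+o(1))\tau$. Let
\[
M_p=S_p\setminus\textstyle\bigcup_q\{|z_{pq}|<\rho_{pq}\}.
\]
Gluing the $M_p$ by $zw=t$ gives a Riemann surface $M$, which is the thickening of $G$. We call the circle $|z|=\rho$ the \emph{waist} of the edge. On $M_p$ we use the round metric.

Put $Y_p=\iota+u_p$, and write $Y_{pq}(z)$ for $Y_p$ in the coordinate $z_{pq}$. Fix a smooth radial cutoff $\chi$, equal to $1$ for $|z|\le1/10$ and to $0$ for $|z|\ge1/5$. On $M_p$ define
\[
X_p=Y_p+\sum_q\chi(z_{pq})Z_{pq},\qquad Z_{pq}=c\log|z|+Y_{qp}(t/z)-Y_{qp}(0).
\]
With $n_{pq}=Y_{pq}(0)+c\log\rho$, we have for $|z|\le1/10$
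\begin{equation}\label{neck}
X_p-n_{pq}=\big(Y_{pq}(z)-Y_{pq}(0)\big)+\big(Y_{qp}(w)-Y_{qp}(0)\big)+c\log(|z|/\rho).
\end{equation}
The right side is defined on both sides of the waist, and is unchanged when $p$ and $q$ are exchanged. Put
\begin{equation}\label{d}
d_{pq}=n_{pq}-n_{qp}=Y_{pq}(0)-Y_{qp}(0)+c\log|t| .
\end{equation}
If points $x_p\in\R^3$ satisfy $x_q-x_p=d_{pq}$, then the maps $x_p+X_p$ fit together into a $W^{2,8}_{\rm loc}$ map $X$. We call the $x_p$ the \emph{centers}. They exist over any subtree of $G$, and they exist globally if the $d_{pq}$ sum to zero around every cycle. In any case $dX$ and $Q$ are defined on all of $M$.

Let $\Lambda_p$ equal $\min(1,\tau_{pq}/|z_{pq}|)$ on each disc $\{|z_{pq}|\le1/5\}$, and $0$ elsewhere on $S_p$. Directly from the definitions,
\begin{equation}\label{basic}
|dX_p-dY_p|\le C\Lambda_p\ \text{ on }M_p,\qquad\|\Lambda_p\|_{L^8}\le C\sigma^{1/4},\qquad\|\Lambda_p\|_{L^{3/2}}\le C\sigma .
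\end{equation}

\section{The linearized equation}\label{linear}

\subsection*{The kernel and the substitute kernel}
Write $J(\iota+u)=\iota+J'(u)+J(u)$ with $J'$ linear, and let $\mathcal Lu=\Delta u+2J'(u)$ on $\mathbb S^2$. This operator is elliptic. It is self-adjoint because \eqref{H} is the Euler--Lagrange equation of $\int\frac12|dX|^2-\frac23X\cdot J(X)$. The next lemma is known (see \cite{CM}), and we include a short proof.

\begin{lemma}\label{kernel}
The kernel $\mathcal K$ of $\mathcal L$ is the direct sum of the constants and the conformal vector fields of $\mathbb S^2$.
\end{lemma}

\begin{proof}
These lie in $\mathcal K$ by the invariance of \eqref{H}. Conversely, let $u=\phi\iota+V\in\mathcal K$ with $V$ tangent. By linearizing \eqref{laws}, the quadratic differential $(\iota_z\cdot u_z)dz^2=(\iota_z\cdot V_z)dz^2$ is holomorphic, hence zero. So $V$ is conformal and $\phi\iota\in\mathcal K$. Then $0=\iota\cdot\mathcal L(\phi\iota)=\Delta\phi+2\phi$, so $\phi=a\cdot\iota$ for some $a\in\R^3$. Thus $\phi\iota$ is $a$ minus the tangential part of $a$, and the latter is conformal.
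\end{proof}

Fix a smooth radial function $\psi\ge0$, not identically zero, supported in $\{1/4<|z^0|<1/3\}$. Define $\psi_p$ on $S_p$ by using it in the coordinate $z^0_{pq}$ of one chosen neighbor $q$. Elements of $\mathcal K$ are real analytic, so $\int\psi_p|k|^2$ is positive definite on $\mathcal K$. Hence, for $s\in\{3/2,8\}$ and $E\in L^s$, there are unique $u\in W^{2,s}$ and $k\in\mathcal K$ with
\begin{equation}\label{inverse}
\mathcal Lu=E+\psi_pk,\qquad u\perp\mathcal K,\qquad\text{and then}\quad\|u\|_{W^{2,s}}\le C\|E\|_{L^s}.
\end{equation}
The constant is absolute, since all the $\psi_p$ are congruent.

\subsection*{The fixed point map}
Given $\xi\in\mathcal P$, define on $S_p$
\[
R_p=\sum_q\big(Z_{pq}\Delta\chi+2\nabla\chi\cdot\nabla Z_{pq}\big),\qquad
E_p=2\big(J(Y_p)-1_{M_p}J(X_p)\big)-2J(u_p)-R_p .
\]
By \eqref{basic},
\begin{equation}\label{E}
|E_p|\le C\Lambda_p+C\epsilon|du_p| .
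\end{equation}
On a waist let $\Theta=(zX_z)\cdot(zX_z)=(wX_w)\cdot(wX_w)$. Let $\alpha$, $\beta_{pq}$, $\beta_{qp}$ be the mean values of $\Theta$, $\Theta/z$, $\Theta/w$ over the waist.

For a close flow $F$ define $\Phi(\xi,F)=\xi'$ as follows. Let $(u_p',k_p)$ solve \eqref{inverse} with $E=E_p$, and put
\[
t'=t+\alpha,\qquad\zeta'_{pq}=\zeta_{pq}-\frac{2\overline{\beta_{pq}}}{\tau},\qquad c'_{pq}=-F_{pq}-\frac1{2\pi}\oint_{|z|=\rho}X_p\times dX_p .
\]
The circle is oriented counterclockwise in $z$. The integral is unchanged by translating $X_p$, and exchanging $p$ and $q$ reverses the orientation. So $c'_{qp}=-c'_{pq}$.

\begin{lemma}\label{selfmap}
$\Phi$ is continuous in $(\xi,F)$ for the product topology, and it takes values in $\mathcal P$.
\end{lemma}

\begin{proof}
Each component depends on finitely many variables. The function $E_p$ is uniformly bounded, and it converges almost everywhere when these variables converge. So it is continuous with values in $L^8$. Continuity of the other components is clear.

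By \eqref{basic}, \eqref{inverse} and \eqref{E}, $\|u_p'\|_{W^{2,8}}\le C(\sigma^{1/4}+\epsilon^2)\le\epsilon$. On the waist $|X_p-n_{pq}|\le C\tau$ and $|dX_p|\le C$, so
\begin{equation}\label{c}
|c'+F|\le C\tau^2 .
\end{equation}
This gives the bound on $c'$ in \eqref{box}. Differentiating \eqref{neck},
\begin{equation}\label{Xz}
zX_z=z\,\partial Y_{pq}(z)-w\,\partial Y_{qp}(w)+c/2 .
\end{equation}
Let $\mathbf a=\frac12(\Be_1-i\Be_2)$, so that $\mathbf a\cdot\mathbf a=\mathbf a\cdot v=0$ and $\mathbf a\cdot\bar{\mathbf a}=\frac12$. Since $\delta^2\le\epsilon$, on the waist we have
\[
\partial Y_{pq}=\mathbf a-\tfrac12\bar\zeta_{pq}v+O(\epsilon),\qquad\partial Y_{qp}=\bar{\mathbf a}+\tfrac12\bar\zeta_{qp}v+O(\epsilon).
\]
Hence $zX_z=z\mathbf a-w\bar{\mathbf a}-\frac12(\tau+z\bar\zeta_{pq}+w\bar\zeta_{qp})v+O(\epsilon\tau)$, and
\[
\Theta=\tfrac14\tau^2-t+\tfrac12\tau(z\bar\zeta_{pq}+w\bar\zeta_{qp})+O(\epsilon\tau^2).
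\]
Therefore $|t'-\tau^2/4|\le C\epsilon\tau^2$ and $|\zeta'|\le C\epsilon$. Finally, $C\epsilon\le\delta$.
\end{proof}

We call $\xi$ a \emph{solution} for the close flow $F$ if $\Phi(\xi,F)=\xi$.

\begin{prop}\label{solution}
For a solution, every $k_p$ vanishes, $X$ satisfies \eqref{H}, $Q\equiv0$, and
\begin{equation}\label{force}
\oint_{|z_{pq}|=\rho}\omega_X=-2\pi F_{pq}.
\end{equation}
\end{prop}

\begin{proof}
Since $\Delta Y_p+2J(Y_p)=\mathcal Lu_p+2J(u_p)$, the equation for $u_p$ reads
\[
\Delta Y_p=-2\cdot1_{M_p}J(X_p)-R_p+\psi_pk_p .
\]
In particular $Y_p$ is harmonic in each removed disc. Hence $Z_{pq}$ is harmonic for $|z|>\rho$, and
\[
\Delta X+2J(X)=\psi_pk_p\quad\text{on }M_p .
\]
As $X$ is $W^{2,8}$ across the waists, it is a smooth solution of \eqref{H} near them. The first two terms on the right of \eqref{neck} are harmonic in the discs $|z|<\rho$ and $|w|<\rho$ respectively. So $\oint*dX=2\pi c$, and $c'=c$ gives \eqref{force}.

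\emph{The $k_p$ vanish.} Integrating the first identity in \eqref{laws} over $M_p$ gives $\int\psi_pk_p=2\pi\sum_qF_{pq}=0$. Next let $h\partial_z$ be a holomorphic vector field on $S_p$. In each coordinate $z=z_{pq}$ we have $h=h_0+h_1z+h_2z^2$. The boundary term for the second identity in \eqref{laws} is
\[
\oint_{|z|=\rho}h\,\Theta\,z^{-2}dz=2\pi i\,(h_0\beta_{pq}+h_1\alpha+h_2t\beta_{qp})=0 ,
\]
because $\alpha$ and the $\beta$'s vanish at a fixed point. Thus $\int\psi_pk_p\cdot dX_p(V)=0$ for every conformal field $V$. By Lemma \ref{kernel} we can write $k_p=a+d\iota(V)$. On the support of $\psi_p$ we have $X_p=\iota+u_p$, so
\[
\int\psi_p|k_p|^2=-\int\psi_pk_p\cdot du_p(V)\le C\epsilon\int\psi_p|k_p|^2 .
\]
Hence $k_p=0$, and $Q$ is holomorphic on $M$.

\emph{$Q$ vanishes.} Let $\Omega_p$ be the part of $S_p$ where all $|z_{pq}|\ge1/20$, and let $m=\sup_p\sup_{\Omega_p}|Q|$, which is finite. On the annulus $20|t|\le|z|\le1/20$ we have $Q=\Theta z^{-2}dz^2$. The Laurent coefficients of $\Theta$ of orders $-1,0,1$ vanish, so
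\[
\Theta=\sum_{j\ge2}(A_jz^j+B_jw^j),\qquad|B_j|\le C\,20^jm ,
\]
by Cauchy's estimate on $|w|=1/20$. The differential $Q_{pq}=\sum_{j\ge2}B_jt^jz^{-j-2}dz^2$ is holomorphic on $\{|z|>20|t|\}\subset S_p$, including the point $z=\infty$. It is bounded by $C|t|^2m$ on $\Omega_p$. The difference $Q-\sum_qQ_{pq}$ extends holomorphically from $M_p$ to the sphere $S_p$, so it is zero. Therefore $m\le C\sigma^4m$, and $m=0$.
\end{proof}

\section{The Geometry of the Solutions}\label{geometry}

Throughout this section $\xi$ is a solution for a close flow $F$. For an edge $pq$ put $\nu=-c/|c|$. By \eqref{c}, $\nu=v+O(\sigma)$.

\subsection*{Estimates near a neck}

\begin{lemma}\label{fine}
\begin{enumerate}
\item $|X_p-\iota|\le C\lambda(\sigma)$ on $M_p$, and $|X_p-\iota|\le C\sigma$ on $\Omega_p$.
\item $d_{pq}=(2+2\lambda(\tau))v+O(\sigma)$.
\item $\nu\cdot(X_p-n_{pq})\le C\tau-\frac\tau2\log(|z|/\rho)$ for $\rho\le|z|\le1/20$.
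\end{enumerate}
\end{lemma}

Note that (3) involves only the weight of the given neck, however small it is compared with $\sigma$.

\begin{proof}
Write $u=u_p$. By \eqref{basic}, \eqref{inverse} and \eqref{E}, $\|u\|_{W^{2,3/2}}\le C\sigma+C\epsilon\|u\|_{W^{2,3/2}}$. Hence
\begin{equation}\label{sigma}
\|u\|_{C^0}+\|du\|_{L^6}\le C\sigma ,
\end{equation}
and (1) follows.

On $D=\{|z|<1/10\}$ we have $\Delta u=-2J'(u)-2J(u)+E'$, where $E'=2(J(Y_p)-1_{M_p}J(X_p))$. Here $|E'|\le C\min(1,\tau/|z|)$, so $\|E'\|_{L^3(D)}\le C\tau^{2/3}$. Write $u=u_1+u_2$ on $D$, where $u_2$ is the logarithmic potential of $1_DE'\,dA$ in the coordinate $z$. The $L^3$ estimate for $u_2$, and the Schauder estimate for $\Delta u_1=-2J'(u)-2J(u)$, give
\begin{equation}\label{split}
\|u_2\|_{C^{1,1/3}(D)}\le C\tau^{2/3},\qquad\|u_1\|_{C^2(\{|z|\le1/20\})}\le C\epsilon .
\end{equation}
So $dY_{pq}$ oscillates by at most $C\tau$ on $\{|z|\le\rho\}$. The same holds for $dY_{qp}$. Put $a=\partial Y_{pq}(0)$ and $b=\partial Y_{qp}(0)$. By \eqref{Xz}, $\Theta=(za-wb+c/2)^2+O(\tau^3)$ on the waist. Thus $0=\beta_{pq}=c\cdot a+O(\tau^2)$, that is,
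\begin{equation}\label{tilt}
|\nu\cdot dY_{pq}(0)|\le C\tau .
\end{equation}

On $\{|z|\le1/20\}$ the Hessian of $\nu\cdot(\iota+u_1)$ in the coordinate $z$ is at most $-\frac12I$. By \eqref{split} and \eqref{tilt} its gradient at $0$ is $O(\tau^{2/3})$. Therefore
\[
\nu\cdot(Y_{pq}(z)-Y_{pq}(0))\le C\tau^{2/3}|z|-\tfrac14|z|^2\le C\tau^{4/3}.
\]
The second term on the right of \eqref{neck} is $O(\tau)$ for $|z|\ge\rho$, and $\nu\cdot c\le-\tau/2$. This proves (3).

For (2), note that $\nu\cdot J(X_p)$ is unaffected by the term $c\log|z|$, since $c$ is parallel to $\nu$. The remaining term of $X_p-Y_p$ has gradient $O(\tau^2/|z|^2)$. Hence $|\nu\cdot E'|\le C\min(1,\tau^2/|z|^2)$. This function has $L^2$ norm $O(\tau)$, and by scaling its convolution with $1/|z|$ is $O(\tau)$. So $\|\nu\cdot u_2\|_{C^1(D)}\le C\tau$. By \eqref{sigma}, $\nu\cdot u_1$ is then $O(\sigma)$ in $C^0(D)$, and its Laplacian is $O(\sigma)$ in $L^6(D)$. Its gradient at $0$ is therefore $O(\sigma)$.

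With \eqref{tilt} we get $|\nu\cdot d\iota|\le C\sigma$ at $z=0$. At that point $\iota=\nu+o(1)$, so in fact $\iota=\nu+O(\sigma)$. Thus $Y_{pq}(0)=v+O(\sigma)$, and likewise $Y_{qp}(0)=-v+O(\sigma)$. Finally $c\log|t|=2\lambda(\tau)v+O(\tau)$, and \eqref{d} gives (2).
\end{proof}

\begin{lemma}\label{local}
For adjacent $p,q$, the map $X$ is an embedding on $M_p\cup M_q$.
\end{lemma}

\begin{proof}
We choose a large absolute constant $K$ and then decrease $\sigma_0$. Normalize so that $x_p=0$. For each edge let $\mathcal C_K=\{\rho/K\le|z|\le K\rho\}\subset M$. Let $M_p^K$ be the part of $M_p$ where all $|z_{pq'}|\ge K\rho_{pq'}$.

(a) \emph{$X$ embeds $\mathcal C_{K^2}$.} Write $z=\rho e^{s+i\theta}$. By \eqref{neck}, on this annulus $(X-n_{pq})/\tau$ differs by $o(1)$ in $C^1$ from the catenoid $\cosh s\,(\cos\theta\,\Be_1+\sin\theta\,\Be_2)-sv$.

(b) \emph{$X$ embeds $M_p^K$.} On this set $|dX-d\iota|\le C(\epsilon+1/K)$. Any two of its points $y,y'$ are joined within it by a path of length at most $C|\iota(y)-\iota(y')|$: follow a minimizing geodesic and go around the removed discs. Hence $|X(y)-X(y')|\ge\frac12|\iota(y)-\iota(y')|$.

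(c) \emph{$X(\mathcal C_K)$ misses $X((M_p\cup M_q)\setminus\mathcal C_{K^2})$.} The first set lies within $CK\rho$ of $n_{pq}$. Comparing with a point of the circle $|z|=K\rho$ and using (b), points of $M_p^K\setminus\mathcal C_{K^2}$ are mapped at least $K^2\rho/C-CK\rho$ away from $n_{pq}$. Points in the annuli $\mathcal C_K$ of other edges at $p$ are mapped at least $1/C$ away. The same holds on $M_q$.

(d) \emph{$\nu\cdot(X-n_{pq})$ is negative on $M_p\setminus\mathcal C_K$ and positive on $M_q\setminus\mathcal C_K$.} On $M_p$ this is Lemma \ref{fine}(3) where $|z|\le1/20$. Elsewhere the function equals $v\cdot\iota-1+o(1)<0$. The claim on $M_q$ is symmetric.

Statements (a), (b), (c), applied to all edges at $p$, show that $X$ embeds $M_p$. The same is true for $M_q$. If a point of $M_p$ and a point of $M_q$ have the same image, then by (d) one of them is in $\mathcal C_K$. By (c) and (a) they coincide.
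\end{proof}

So $X$ is a conformal immersion with $H\equiv1$, and $X(M_p)$ lies in the ball of radius $1.1$ about $x_p$.

\subsection*{Chains}
A \emph{chain} is a finite or infinite path $p_0,p_1,\dots$ in $G$ whose interior vertices have valence two. Both $F^0=\tau v$ and $F$ are constant along it.

\begin{lemma}\label{chain}
\begin{enumerate}
\item Along a chain, $x_{p_i}-x_{p_k}=(i-k)(2v+o(1))$, and $X$ is injective on $\bigcup M_{p_i}$. The centers lie within $C$ of the half-line from $x_{p_0}$ in the direction $F$. The set $\{x_{p_0},\dots,x_{p_m}\}$ is within Hausdorff distance $C$ of the segment $[x_{p_0},x_{p_m}]$.
\item Given $\sigma$, $\tau_*>0$ and $\varepsilon>0$, there is $m_0$ with the following property. For every configuration, every solution, and every chain with $m\ge m_0$ edges and $\tau\ge\tau_*$,
\[
|x_{p_m}-x_{p_0}-mP(F)|\le\varepsilon m .
\]
\end{enumerate}
\end{lemma}

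\begin{proof}
The first sentence of (1) follows from Lemmas \ref{fine}(2) and \ref{local}. The integral of $\mu_{X-x_{p_0}}$ over the first waist is $O(\tau)$, since the waist has length $O(\tau)$. So is the integral of $\mu_{X-x_{p_i}}$ over the $i$-th waist. These waists are homologous, so \eqref{torque} and \eqref{force} give $|(x_{p_i}-x_{p_0})\times F|\le C\tau$. Each step has length at most $3$ and a positive component along $F$, and the rest of (1) follows.

For (2), suppose first that $G$ is a single two-sided infinite chain. By (1), $X$ is a proper embedding of an annulus. By Theorem \ref{known} and \eqref{force}, its image is an unduloid of parameter $|F|$ with axis parallel to $F$. Each waist is an essential loop of length $O(\sigma)$, so it stays within $O(\sigma)$ of the axis. It is therefore within $o(1)$ of the center of a neck of the unduloid. Consecutive waists differ by $2v+o(1)$, and consecutive necks differ by $P(F)=2v+o(1)$. So consecutive waists correspond to consecutive necks. Since the waist of $p_ip_{i+1}$ is within $o(1)$ of $x_{p_i}+v$, we obtain
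\begin{equation}\label{line}
|x_{p_{i+k}}-x_{p_i}-kP(F)|\le1\quad\text{for all }i,k .
\end{equation}

Now fix an integer $k>4/\varepsilon$. We claim that there is $L$ such that \eqref{line} holds for this $k$, with $2$ in place of $1$, in every chain with $\tau\ge\tau_*$, whenever $p_i$ and $p_{i+k}$ are at least $L$ steps from its ends. Otherwise take counterexamples with $L\to\infty$, and shift indices so that $i=0$. The frames, the vectors $F^0$ and $F$, and the parameters \eqref{box} range over compact sets. So a subsequence converges at each vertex and edge. The equations $\mathcal Lu_p=E_p$, $u_p\perp\mathcal K$, $\alpha=\beta=0$ and $c'=c$ pass to the limit, as in Lemma \ref{selfmap}. The limit is a solution on the two-sided chain which violates \eqref{line}. This proves the claim.

Summing over consecutive blocks of $k$ edges, the error in (2) is at most $2m/k+C(L+k)$. This is less than $\varepsilon m$ for large $m$.
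\end{proof}

\begin{lemma}\label{twochains}
Let $p_0,p_1,\dots$ and $p_0,p_1',\dots$ be chains of at least two edges each, with $p_1\ne p_1'$. Suppose that their weights $\tau,\tau'$ and the angle $\vartheta$ between their directions $v,v'$ satisfy \eqref{angle}. If $C_0$ is large enough, then for all $i,k\ge1$ the sets $X(M_{p_i})$ and $X(M_{p_k'})$ are disjoint, and $|x_{p_i}-x_{p'_k}|\ge1$.
\end{lemma}

\begin{proof}
Since $\vartheta\ge1$, we have $|iv-kv'|^2\ge(i-k)^2+0.9\,ik\ge0.2\,(i+k)^2$. The middle expression is at least $2.8$ unless $i=k=1$. Outside that case Lemma \ref{chain}(1) gives $|x_{p_i}-x_{p_k'}|\ge3$, which suffices. If $i=k=1$ and $\vartheta\ge\pi/2$, the distance exceeds $2.5$, which also suffices.

Let $i=k=1$ and $\vartheta<\pi/2$. Write $\lambda=\lambda(\tau)$ and $\lambda'=\lambda(\tau')$. By Lemma \ref{fine}(2) and \eqref{angle},
\begin{align*}
|x_{p_1}-x_{p_1'}|&\ge4\sqrt{(1+\lambda)(1+\lambda')}\,\sin(\vartheta/2)-C\sigma\\
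&\ge(2+\lambda+\lambda')\Big(1-\frac{\lambda+\lambda'}2+\frac{\sqrt3}2C_0\sigma\Big)-C\lambda(\sigma)^2-C\sigma\ \ge\ 2+(C_0-C)\sigma .
\end{align*}
Let $\Be$ be the unit vector from $x_{p_1}$ towards $x_{p_1'}$. It makes an angle of at least $\pi/4-o(1)$ with both $v$ and $-v$. The vertex $p_1$ has valence two, and its two discs $\{|z|<1/20\}$ are centered near $\pm v$. By Lemma \ref{fine}(1), $\Be\cdot X_{p_1}<1$ on the parts of $M_{p_1}$ in these discs, and $\Be\cdot X_{p_1}\le1+C\sigma$ elsewhere. Similarly $-\Be\cdot X_{p_1'}\le1+C\sigma$. We now fix $C_0>3C$, where $C$ is the largest constant in this proof. Then a plane orthogonal to $\Be$ separates the two sets.
\end{proof}

\section{The Main Theorem}\label{final}

\begin{theorem}\label{main}
There are absolute constants $C_0,\sigma_0>0$ such that the following hold for $0<\sigma\le\sigma_0$.
\begin{enumerate}
\item Let $\Gamma$ be a $\sigma$-admissible network and let $\eta>0$. For every sufficiently large $N$ there is a properly embedded CMC surface $\Sigma$, diffeomorphic to the thickening of $\Gamma$, such that $N^{-1}\Sigma$ is within Hausdorff distance $\eta$ of $\Gamma$. The end corresponding to a ray $e$ is asymptotic to an unduloid of parameter $\tau(e)$ with axis parallel to $e$.
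\item The thickening of the graph of any $\sigma$-admissible tower can be properly embedded in $\R^3$ as a CMC surface.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove both parts together. In case (1) we translate a vertex to the origin and set $\Gamma_\infty=\Gamma_1=\Gamma$. There is then only the level $j=1$, and the rays are kept.

\emph{Step 1: the flows.} Orient the edges of $\Gamma_\infty$, and let $F^0_e$ be the force of $e$ at its initial point. If $e$ has level $j$, let $\vec e$ be its edge vector in $\Gamma_j$, and put $l_e=|\vec e|/T(\tau(e))$. Then $\vec e=l_eP(F_e^0)$.

Choose a basis of $H_1(\Gamma_j;\mathbb Z)$. The edges of level less than $j$ form a connected graph, so we can complete each basis element to a cycle $\gamma_{j,i}$ of $\Gamma_\infty$ by adding such edges. All the $\gamma_{j,i}$ together form a basis of $H_1(\Gamma_\infty;\mathbb Z)$. For a tuple $f_j=(f_{j,i})_i$ of vectors in $\R^3$, with its Euclidean norm, put
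\[
\phi_j(e)=\sum_i\gamma_{j,i}(e)f_{j,i},\qquad F_e=F_e^0+\sum_j\phi_j(e).
\]
On rays $F=F^0$. The forces $F$ are balanced at every vertex, and on level $j$ they depend only on the $f_k$ with $k\ge j$. If $f_j\ne0$, then $\phi_j$ is nonzero on some edge of level $j$. Writing $\sum^{(j)}$ for a sum over the edges of level $j$, we have
\begin{equation}\label{closed}
\textstyle\sum^{(j)}l_e\,\phi_j(e)\cdot P(F_e^0)=\sum^{(j)}\phi_j(e)\cdot\vec e=0 ,
\end{equation}
because the cycles of $\Gamma_j$ close up in $\R^3$.

\emph{Step 2: the sizes of the perturbations.} Consider the edges, the rays and the origin of $\Gamma_j$. Choose $\eta_j>0$ so that any two disjoint ones stay at least $\eta_j$ apart under the following perturbations. The endpoints and the origin are moved by at most $\eta_j$. In case (2), the directions of the rays are also moved by at most $\eta_j$; this is possible because these directions are distinct. In case (1) we also require $\eta_1\le\eta/2$.

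We choose radii $r_j>0$ and numbers $\theta_j>0$ so that, whenever $|f_k|\le r_k$ for all $k$, the series for $F$ converges uniformly and the following hold for each $j$.
\begin{enumerate}
\item[(a)] $|F_e-F_e^0|\le\sigma\tau(e)$ on level $j$, and $\sum^{(j)}l_e|P(F_e)-P(F_e^0)|\le\eta_j/2$.
\item[(b)] On the edges replacing the rays of $\Gamma_j$, the directions of $F$ and $F^0$ differ by at most $\eta_j$.
\item[(c)] If $|f_j|=r_j$, then $\sum^{(j)}l_e\,\phi_j(e)\cdot P(F_e)\ge\theta_j$.
\end{enumerate}
Conditions (a) and (b) hold if $r_j$ and the later radii are small. Given $r_j$, suppose first that $f_k=0$ for $k>j$. Then $\phi_j=F-F^0$ on level $j$, so by \eqref{closed} and \eqref{monotone} the sum in (c) is positive on the sphere $|f_j|=r_j$. Let $2\theta_j$ be its minimum. Then (c) holds if the later radii are small enough. (If $\Gamma_j$ has genus zero, (c) is vacuous and we put $\theta_j=1$.) Allot to $\phi_k$ the fraction $2^{-k}$ of each of these tolerances. Each $r_k$ is then subject to finitely many conditions, and the radii can be chosen inductively.

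\emph{Step 3: the lengths.} Given numbers $N_j$, subdivide each edge $e$ of level $j$ into $m_e=\lceil N_jl_e\rceil$ edges, and each remaining ray into infinitely many. This gives a configuration $(G,F^0)$, for which $F$ is a close flow by (a). Let $D_e$ be the sum of the $d_{pq}$ along the chain of $e$. For a solution, $|D_e|\le3m_e$.

Choose $\varepsilon_j\in(0,\eta_j/2]$ with $\varepsilon_j\max_e|\phi_j(e)|<\theta_j$ for all $|f_j|\le r_j$. By Lemma \ref{chain}(2), we can choose $N_1,N_2,\dots$ inductively so large that every solution satisfies
\begin{equation}\label{N}
\sum_{\operatorname{level}(e)<j}3m_e+{\sum}^{(j)}\big|D_e-N_jl_eP(F_e)\big|\le\varepsilon_jN_j .
\end{equation}
Later choices do not affect this, since $m_0$ in that lemma does not depend on the configuration. We also require that $m_e\ge2$ and that $\eta_jN_j$ exceed a large absolute constant. In case (1), $N=N_1$ can be any sufficiently large number.

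\emph{Step 4: the fixed point.} Put $\Pi_{j,i}=\sum_e\gamma_{j,i}(e)D_e$ and $\Pi_j=(\Pi_{j,i})_i$. Let $\pi_j$ be the nearest point projection onto the ball $B_j=\{|f_j|\le r_j\}$. By Lemma \ref{selfmap},
\[
\big(\xi,(f_j)_j\big)\longmapsto\big(\Phi(\xi,F),(\pi_j(f_j-\Pi_j))_j\big)
\]
is a continuous map of $\mathcal P\times\prod_jB_j$ into itself. This is a compact convex subset of a Hausdorff locally convex space, so the Schauder--Tychonoff theorem gives a fixed point. Its first component is a solution for $F$.

Suppose $\Pi_j\ne0$ at this fixed point. Then $|f_j|=r_j$, and $\Pi_j$ is a negative multiple of $f_j$. But (c) and \eqref{N} give
\[
f_j\cdot\Pi_j=\sum_e\phi_j(e)\cdot D_e\ge N_j\theta_j-\varepsilon_jN_j\max_e|\phi_j(e)|>0 ,
\]
a contradiction. So all periods vanish, and $X:M\to\R^3$ is a single valued immersion with $H\equiv1$.

\emph{Step 5: embeddedness.} Put the center corresponding to the origin of $\Gamma_1$ at $0$. By \eqref{N}, all centers on chains of level less than $j$ lie within $\eta_jN_j$ of $0$. Summing along a path and using (a) and \eqref{N}, we get $|x_p-N_jp|\le\eta_jN_j$ for each vertex $p\ne0$ of $\Gamma_j$.

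Each edge or ray $e$ of $\Gamma_j$ has a chain in $G$. For a ray in case (2), we mean the chain of the edge of level $j+1$ which replaces it. By Lemma \ref{chain}(1) and (b), the centers of this chain lie within $C$ of $N_je^*$, where $e^*$ is a perturbation of $e$ as in Step 2. Hence the centers of chains belonging to disjoint edges or rays of $\Gamma_j$ are at least $\eta_jN_j-2C\ge3$ apart. If $e$ does not contain the origin, the same bound holds between its chain and all chains of level less than $j$.

Let $G_j$ be the union of the chains of level less than $j$ and the chains of the edges and rays of $\Gamma_j$. We claim that for distinct vertices $p,p'$ of $G_j$ we have $|x_p-x_{p'}|\ge1$, and $X$ is injective on $M_p\cup M_{p'}$. We use induction on $j$, and may assume that $p\notin G_{j-1}$ if $j\ge2$. Then $p$ is on the chain of an edge or ray $e$ of $\Gamma_j$, and $e$ does not contain the origin if $j\ge2$. There are three cases.
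\begin{itemize}
\item If $p'$ is on the same chain, use Lemma \ref{chain}(1).
\item If $p'$ is on the chain of some $e'$ which shares an endpoint with $e$, then \eqref{angle} holds at that endpoint, and we use Lemma \ref{twochains}.
\item Otherwise the centers are at least $3$ apart, by the previous paragraph.
\end{itemize}
This proves the claim. The $G_j$ exhaust $G$, so $X$ is injective. The centers are $1$-separated, and each compact set $X(M_p)$ lies within $1.1$ of its center. So $X$ is proper.

In case (1) the chain of a ray has exactly the force of that ray. Lemma \ref{chain}(1) then bounds the Hausdorff distance by $\eta_1+C/N$, which is at most $\eta$ for large $N$. The statement about the ends follows from Theorem \ref{known} and \eqref{force}.
\end{proof}

\begin{theorem}\label{classification}
A connected surface without boundary can be properly embedded in $\R^3$ with $H\equiv1$ if and only if it is orientable and is none of the following:
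\begin{enumerate}
\item a closed surface of positive genus;
\item a closed surface with one point removed;
\item a closed surface of positive genus with two points removed.
\end{enumerate}
In particular, a connected properly embedded CMC surface of finite genus $g$ with $k<\infty$ ends exists if and only if $k\ge3$, or $g=0$ and $k\in\{0,2\}$.
\end{theorem}

\begin{proof}
A properly embedded surface separates $\R^3$ and is therefore orientable. The three listed types are excluded by Theorem \ref{known}. The sphere and the annulus are realized by the round sphere and the unduloids. Every other orientable surface not in the list is open, and has infinite genus or at least three ends. It is realized by Proposition \ref{towers} and Theorem \ref{main}(2).
\end{proof}

\end{document}
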